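\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,esint}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Cb}{\mathbf C}
\newcommand{\Gb}{\mathbf G}
\newcommand{\Mb}{\mathbf M}
\newcommand{\eb}{\mathbf e}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Jc}{\mathcal J}
\newcommand{\mf}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
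\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Id}{Id}

\title[Currents with a Lipschitz semicalibration]{Singular sets and tangent cones of currents with a Lipschitz semicalibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be an $m$-dimensional integral current semicalibrated by a Lipschitz form. We prove that, away from a set of Hausdorff dimension at most $m-3$, the rescalings of $T$ converge at a power rate to a unique tangent cone, and the interior singular set lies in countably many $(m-2)$-dimensional $C^{1,\kappa}$ submanifolds. Rectifiability and $\Hc^{m-2}$-a.e.\ uniqueness were previously known for $C^{2,\kappa_0}$ forms. The Lipschitz hypothesis is sharp on the H\"older scale.
\end{abstract}

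\maketitle
\tableofcontents

\section{Introduction}

This article is about the interior singularities of the following class of currents.

\begin{definition}
A \emph{semicalibration} on $\R^{m+n}$ is a continuous $m$-form $\omega$ of comass at most $1$ at every point. An $m$-dimensional integral current $T$ is \emph{semicalibrated} by $\omega$ if $\omega(\vec T)=1$ holds $\|T\|$-almost everywhere.
\end{definition}

A point of $\spt T\setminus\spt\partial T$ is \emph{regular} if $T$ is a multiple of an oriented $C^1$ submanifold near it. The other points of $\spt T\setminus\spt\partial T$ form the singular set $\Sing(T)$. For smooth $\omega$, elliptic regularity shows that this is the usual notion.

For area-minimizing currents, Almgren \cite{Alm} proved that $\dim_{\Hc}\Sing(T)\le m-2$; see also De Lellis and Spadaro \cite{DS14,DS16}, and \cite{NR} for ambient manifolds of class $C^{2,\alpha}$. Rectifiability of $\Sing(T)$ and uniqueness of tangent cones at $\Hc^{m-2}$-a.e.\ point are due to De Lellis, Minter and Skorobogatova \cite{DSk,DMS} and, independently, to Krummel and Wickramasekera \cite{KW12,KW34}. The latter authors also obtain normal forms at $\Hc^{m-2}$-a.e.\ branch point. Measure bounds for parts of the singular set are proved in \cite{KW34,CS}.

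For semicalibrated currents, tangent cones are known to be unique at every point when $m=2$ \cite{PR,DSS17}, and for positive $(p,p)$-cycles \cite{Bel}. In the general case, with $\omega\in C^{2,\kappa_0}$, Spolaor \cite{Spo} proved the dimension bound. Under the same hypothesis, Minter, Parise, Skorobogatova and Spolaor \cite{MPSS} proved that $\Sing(T)$ is countably $(m-2)$-rectifiable and that the tangent cone is unique $\Hc^{m-2}$-a.e.

We weaken the hypothesis of \cite{MPSS} and strengthen both of its conclusions. Write $T_{p,r}$ for the image of $T$ under $q\mapsto(q-p)/r$.

\begin{theorem}\label{t:main}
Let $m\ge3$ and let $T$ be an $m$-dimensional integral current in $\R^{m+n}$, semicalibrated by a locally Lipschitz form. There is a set $\mathcal E$ with $\dim_{\Hc}\mathcal E\le m-3$ such that:
\begin{itemize}
\item[(i)] At each $p\in\spt T\setminus(\spt\partial T\cup\mathcal E)$ there is a unique tangent cone $S_p$. Moreover there are $C,\kappa>0$, depending on $p$, such that
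\[
|T_{p,r}(\chi)-S_p(\chi)|\le Cr^\kappa\|d\chi\|_{C^0}
\]
for all small $r$ and all smooth $m$-forms $\chi$ supported in the unit ball.
\item[(ii)] $\Sing(T)\setminus\mathcal E$ is covered by countably many $(m-2)$-dimensional submanifolds, each of class $C^{1,\kappa}$ for some $\kappa>0$.
\end{itemize}
In particular, $\Sing(T)$ is countably $(m-2)$-rectifiable.
\end{theorem}

In the results on rectifiability and almost everywhere uniqueness quoted above, the exceptional set is shown to be $\Hc^{m-2}$-null. To our knowledge the bound $m-3$ is new even for constant calibrations such as the special Lagrangian form. For general Lipschitz $\omega$, even the bound $\dim_{\Hc}\Sing(T)\le m-2$ appears to be new. That bound fails for H\"older forms.

\begin{theorem}\label{t:example}
Let $Z\subset\R^m$ be compact and nowhere dense. There is an integral current $T$ with $\Sing(T)=Z\times\{0\}$ which is semicalibrated by a form of class $C^{0,\alpha}$ for every $\alpha<1$. In particular $\Hc^m(\Sing(T))$ can be positive.
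\end{theorem}

\begin{remark}
If $m=2$, apply Theorem \ref{t:main} to the product of $T$ with an interval, which is semicalibrated by $\omega\wedge dt$. It follows that $\Sing(T)$ is countable and that every interior tangent cone is unique. So the main theorem of \cite{MPSS} is recovered in all dimensions.
\end{remark}

We do not prove that tangent cones are unique at every point, or that $\Hc^{m-2}\res\Sing(T)$ is locally finite. Our exponents $\kappa$ are not uniform. The proof uses $\omega$ essentially and does not cover general area-minimizing currents.

\subsection{Structure of the article and comparison to \cite{MPSS}}
Part \ref{pt:cones} proves Theorem \ref{t:main}(i) and treats the singular points with a non-flat cone. Part \ref{pt:flat} treats the flat singular points. Part \ref{pt:ex} proves Theorem \ref{t:example}. The argument differs from that of \cite{MPSS} in three ways.
\begin{itemize}
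\item The conical excess decay theorem is replaced by one inequality, Proposition \ref{p:integer}. It bounds the distance of a mass ratio from $\Z$ by the pinching at $m-1$ independent points. Its proof combines slicing with ideas from the two-dimensional theory of White \cite{Wh} and Pumberger and Rivi\`ere \cite{PR}. Inequalities on cross-sections of a spine go back to Simon \cite{Sim95}.
\item The rectifiable Reifenberg theorem is replaced by Lemma \ref{l:decay}, which turns such an inequality into power decay outside a set of dimension $m-3$. It uses quantitative independence as in \cite{NV}, and the local entropy averages of Hochman and Shmerkin \cite{HoS}.
\item No center manifold is built. The semicalibration gives a first order system for the differences of the sheets, and $d\omega$ is never differentiated. We keep Almgren's frequency function and the splitting-before-tilting principle of \cite{DS16}. Infinite order contact is excluded by a Carleman estimate. Halavati and Spolaor \cite{HaS} derived Carleman estimates for stationary multivalued maps from variational identities. Here the coefficients are in effect only log-Lipschitz; see \cite{Jez} for unique continuation below the Lipschitz threshold, and \cite{IS} for curves in Lipschitz almost complex structures.
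\end{itemize}

\section{Preliminaries and notation}

Balls in $\R^{m+n}$ and $\R^m$ are written $\Bb_r(p)$ and $B_r(x)$. We set $\Cb_r(x)=B_r(x)\times\R^n$, and $\mathbf p$ is the projection onto $\pi_0=\R^m\times\{0\}$. The component of a vector $v$ normal to $\vec T$ is $v^\perp$. For $Q$-valued maps $f=\sum_i\llbracket f_i\rrbracket$ and their graphs $\Gb_f$ we follow \cite{DS11,DS15}. A dot denotes $r\partial_r$. In any dimension we put
\[
\phi(x)=\tfrac18(1-|x|^2)_+^4,\qquad\psi(x)=(1-|x|^2)_+^3,\qquad\text{so that}\quad D\phi=-\psi x,\quad\psi^2\le8\phi .
\]

Theorem \ref{t:main} is local. After composing the coefficients of $\omega$ with the projection onto a closed ball and rescaling, it suffices to prove it in $\Bb_1$ under the following assumption.

\begin{assumption}\label{a:main}
$m\ge3$, the integral current $T$ has compact support, $\partial T\res\Bb_2=0$, and $T$ is semicalibrated by a form $\omega$ on $\R^{m+n}$ with $\Lip(\omega)\le1$.
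\end{assumption}

If $\Lip(\omega)\le L$, mollifying $\omega$ gives $|\partial S(\omega)|\le CL\,\Mb(S)$. So every current semicalibrated by $\omega$ satisfies
\begin{equation}\label{e:min}
\Mb(T)\le\Mb(T+\partial S)+\Omega\,\Mb(S),\qquad\Omega=CL,
\end{equation}
for all compactly supported integral $(m+1)$-currents $S$. Comparing $T$ with its deformations gives
\begin{equation}\label{e:var}
\Big|\int\dv_{\vec T}X\,d\|T\|\Big|\le\Omega\int|X|\,d\|T\|
\end{equation}
for vector fields $X$ with compact support away from $\spt\partial T$. We use the standard consequences \cite{Sim83}. Mass ratios at points of the support are locally bounded above and below. Sequences with bounded mass and $L\to0$ subconverge to area-minimizing currents, with convergence of masses and supports. In particular tangent cones exist and minimize area.

\subsection{Lipschitz approximation}
Suppose $T$ has bounded support and
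\begin{equation}\label{e:cyl}
\partial T\res\Cb_4=0,\qquad\mathbf p_\sharp(T\res\Cb_4)=Q\llbracket B_4\rrbracket,\qquad Q\ge1 .
\end{equation}
For Borel sets $B\subset B_4$ put $\eb(B)=\|T\|(B\times\R^n)-Q|B|=\frac12\int_{B\times\R^n}|\vec T-\vec\pi_0|^2d\|T\|$, and let $E=\eb(B_4)/|B_4|$. We use the following two results, whose constants depend on $m,n,Q$.

\begin{theorem}\label{t:approx}
Assume \eqref{e:cyl}.
\begin{itemize}
\item[(a)] \cite[Proposition 2.2]{DS14} Let $16^mE<\delta<1$. Let $K$ be the set of $y\in B_3$ such that $\sup\eb(B)/|B|<\delta$, the supremum being over balls with $y\in B\subset B_4$. There is a $Q$-valued map $f$ on $B_3$ with $\Lip(f)\le C\delta^{1/2}$ and $\Gb_f=T$ on $K\times\R^n$.
\item[(b)] \cite[Theorem 1.4]{DSS18} There is $\beta>0$ with the following property. If \eqref{e:min} holds and $E$ is small, there are a $Q$-valued map $f'$ on $B_1$ and a closed set $K'\subset B_1$ such that $\Lip(f')\le CE^\beta$, $\Gb_{f'}=T$ on $K'\times\R^n$, and
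\[
|B_1\setminus K'|+\Big|\eb(B_1)-\tfrac12\int_{B_1}|Df'|^2\Big|\le CE^\beta(E+\Omega^2).
\]
\end{itemize}
\end{theorem}

Part (b) enters only through the next lemma.

\begin{lemma}\label{l:RH}
Let $T$ be semicalibrated by $\omega$, with $\Lip(\omega)\le L\le1$, $\partial T\res\Bb_2=0$ and $\|T\|(\Bb_2)\le M$. There are $C$ and $\gamma\in(0,\frac12]$, depending on $m,n,M$, such that for each oriented plane $\pi$
\[
\int_{\Bb_1}|\vec T-\vec\pi|^4d\|T\|\le C\Big(L^2+\int_{\Bb_2}|\vec T-\vec\pi|^2d\|T\|\Big)^{1+\gamma}.
\]
\end{lemma}

\begin{proof}
We may assume that the bracket is small. By compactness, $\spt T\cap\Bb_{7/4}$ is then close to a union of at most $C(M)$ planes parallel to $\pi$. So $\spt T\cap\Bb_1$ is covered by boundedly many boxes $B_t\times B_h$, with $t=\frac1{100}$ and base parallel to $\pi$, such that $T\res(B_{4t}\times B_h)$ satisfies a rescaled version of \eqref{e:cyl} with $1\le Q\le C(M)$. Apply Theorem \ref{t:approx}(b) to each of them. Over $K'$ we have $|\vec T-\vec\pi|\le CE^\beta$. Taylor expansion of the area gives $\eb(K')=\frac12\int_{K'}|Df'|^2+O(E^{1+2\beta})$. So the mass over $B_1\setminus K'$ is at most $CE^\beta(E+\Omega^2)$, and the estimate follows.
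\end{proof}

\subsection{Two criteria}
Points $x_0,\dots,x_k$ are \emph{$(\rho,r)$-independent} if, for each $l\ge1$, $|x_l-x_0|\le r$ and $x_l$ has distance at least $\rho r$ from the affine span of $x_0,\dots,x_{l-1}$.

\begin{lemma}\label{l:decay}
Let $A\subset\R^d$ be Borel and $k\ge1$. Let $\Nc(x,r)\ge0$, for $x\in A$ and $0<r\le r_0$, be Borel in $x$ and nondecreasing in $r$, with limit $\Nc(x,0)$. Suppose that for all $\alpha\ge0$ and $\rho>0$ there is $C_*\ge1$ such that
\begin{equation}\label{e:crit}
\Nc(x_0,r)-\alpha\le C_*\sum_{l=0}^k\Big[\Nc(x_l,32r)-\Nc(x_l,r)+(\Nc(x_l,32r)-\alpha)^2\Big]
\end{equation}
whenever $r\le1/C_*$, the points $x_l\in A$ are $(\rho,r)$-independent, and $\alpha\le\Nc(x_l,0)\le\Nc(x_l,32r)\le\alpha+1/C_*$ for all $l$.

Then there is a set $\mathcal E$ with $\dim_{\Hc}\mathcal E\le k-1$ such that $\Nc(\cdot,0)$ takes countably many values on $A\setminus\mathcal E$, and for each $x\in A\setminus\mathcal E$ there is $\kappa>0$ with $\Nc(x,r)-\Nc(x,0)\le r^\kappa$ for all small $r$.
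\end{lemma}

\begin{proof}
It suffices to find, for each $s>k-1$, an exceptional set with $\Hc^s(\mathcal E)=0$, and then to intersect these sets along a sequence $s\downarrow k-1$.

\emph{Step 1: many cubes are not thin.} Let $\mf$ be a compactly supported measure with $\mf(B_r(x))\le r^s$ for all balls. Fix an integer $b\ge32$ and $\eta\in(0,1)$. Let $L_j(x)$ be the half-open $b$-adic cube of side $b^{-j}$ containing $x$. Call such a cube $L$, with $\mf(L)>0$, \emph{thin} if all but at most $\eta\,\mf(L)$ of its mass lies at distance less than $b^{-j-1}$ from some affine $(k-1)$-plane.

Let $h(L)$ be the entropy of the normalized measure $\mf\res L$ with respect to the $b^d$ children of $L$. Always $h(L)\le d\log b$. If $L$ is thin, then
\[
h(L)\le\log2+\log(C_db^{k-1})+\eta d\log b .
\]
Choose $\eta$ and $b$, depending only on $s,k,d$, so that the right side is less than $s\log b$. The functions
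\[
\log\frac{\mf(L_j(x))}{\mf(L_{j+1}(x))}-h(L_j(x))
\]
are martingale differences with uniformly bounded second moments. By the strong law of large numbers and the bound $\mf(L_j)\le Cb^{-js}$, we get $\liminf_J\frac1J\sum_{j<J}h(L_j(x))\ge s\log b$ for $\mf$-a.e.\ $x$. So for $\mf$-a.e.\ $x$, the indices $j$ with $L_j(x)$ not thin have positive lower density.

\emph{Step 2: decay on these cubes.} Fix $\alpha$. Take $C_*$ for $\alpha$ and $\rho=1/(b\sqrt d)$. Set $C_1=C_*(1+k/\eta)$ and $\eps(\alpha)=1/(2C_1)$. Put $\theta=\Nc-\alpha$ and
\[
A_{\alpha,i}=\{x\in A:\ \theta(x,0)\ge0,\ \theta(x,1/i)<\eps(\alpha)\}.
\]
We claim that at $\Hc^s$-a.e.\ $x\in A_{\alpha,i}$ there is $\kappa>0$ with $\theta(x,r)\le r^\kappa$ for small $r$. Otherwise, Frostman's lemma \cite[Theorem 8.8]{Mat} gives a nonzero $\mf$ as in Step 1, supported in the Borel subset of $A_{\alpha,i}$ where this fails. Let $r_j=32\sqrt d\,b^{-j}$ and
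\[
W_j=\theta(\cdot,r_j)-\theta(\cdot,r_{j+1})+\eps(\alpha)\theta(\cdot,r_j).
\]
Let $j\ge j_0$ be large, and let $L$ be a cube of side $b^{-j}$ that is not thin. Given $x_0\in L\cap\spt\mf$, Markov's inequality lets us choose successively $x_1,\dots,x_k\in L\cap\spt\mf$ so that $x_0,\dots,x_k$ are $(\rho,r_j/32)$-independent and $W_j(x_l)\le\eta^{-1}\fint_LW_j\,d\mf$ for $l\geq 1$. Apply \eqref{e:crit} and average over $x_0$. This gives $\int_L\theta(\cdot,r_{j+1})\,d\mf\le C_1\int_LW_j\,d\mf$, that is,
\[
\int_L\theta(\cdot,r_{j+1})\,d\mf\le q\int_L\theta(\cdot,r_j)\,d\mf,\qquad q=\frac{C_1+1/2}{C_1+1}<1 .
\]
On thin cubes the same inequality holds with $1$ in place of $q$.

Let $n_j(x)$ count the cubes among $L_{j_0}(x),\dots,L_{j-1}(x)$ that are not thin. Then $\int q^{-n_j}\theta(\cdot,r_j)\,d\mf$ is nonincreasing in $j$. By the Borel--Cantelli lemma, for $\mf$-a.e.\ $x$ we have $\theta(x,r_j)\le j^2q^{n_j(x)}$ for large $j$. By Step 1 this is power decay, a contradiction.

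Finally, countably many of the intervals $[\alpha,\alpha+\eps(\alpha))$ cover $[0,\infty)$. So countably many sets $A_{\alpha,i}$ cover $A$. The claim forces $\Nc(x,0)=\alpha$ at $\Hc^s$-a.e.\ point of each of them.
\end{proof}

\begin{lemma}\label{l:whitney}
Let $A\subset\R^d$ and $\kappa\in(0,1]$. Let $L_x,L_{x,r}:\R^d\to\R^{d'}$ be uniformly bounded linear maps such that, for $x,x'\in A$ and $|x-x'|\le r\le r_0$,
\[
|L_{x,r}-L_x|\le Cr^\kappa,\qquad|L_{x,r}-L_{x',r}|\le C\Big(r^\kappa+\frac{|x-x'|}r\Big),\qquad|L_{x,r}(x'-x)|\le Cr^{1+\kappa}.
\]
If $L_x$ has rank at least $d-k$ at some $x\in A$, then a neighborhood of $x$ in $A$ lies in a $k$-dimensional $C^{1,\kappa/2}$ submanifold whose tangent space at $x$ contains $\ker L_x$.
\end{lemma}

\begin{proof}
Taking $r=|x-x'|^{1/2}$ gives $|L_x-L_{x'}|\le C|x-x'|^{\kappa/2}$. Taking $r=|x-x'|$ gives $|L_x(x'-x)|\le C|x-x'|^{1+\kappa}$. Whitney's extension theorem \cite[Chapter VI]{Ste} gives a $C^{1,\kappa/2}$ map which vanishes on $A$ and has differential $L_x$ there. Apply the implicit function theorem to $d-k$ of its components.
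\end{proof}

\part{Uniqueness of tangent cones}\label{pt:cones}

\section{Main results}

In this part Assumption \ref{a:main} is in force, and constants may depend on $\|T\|(\Bb_2)$. For $p\in\spt T\cap\Bb_1$ and $r\le\frac12$ set
\[
\Theta(p,r)=c_m\int\phi\,d\|T_{p,r}\|,\qquad c_m^{-1}=\int_{\R^m}\phi .
\]
Testing \eqref{e:var} for $T_{p,r}$ with $\phi(q)q$ gives $\dot\Theta=c_m\int\psi|q^\perp|^2d\|T_{p,r}\|(q)+O(r)$. So for large $C_0$ the function $\Nc=\Theta+C_0r$ is nondecreasing, its limit is the density of $T$ at $p$, and
\begin{equation}\label{e:pinch}
r+r^{-m-2}\int_{\Bb_{8r}(p)}|(q-p)^\perp|^2d\|T\|(q)\le C\big(\Nc(p,32r)-\Nc(p,16r)\big).
\end{equation}
For $j\ge100$, let $G_j$ be the Borel set of points $p$ with $\Nc(p,r)-\Nc(p,0)\le r^{2/j}$ for all $r\le1/j$.

\begin{theorem}\label{t:cones}
The set $(\spt T\cap\Bb_1)\setminus\bigcup_jG_j$ has Hausdorff dimension at most $m-3$. If $p\in G_j$ and $\kappa=1/j$, then the following hold, with constants independent of $p\in G_j$.
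\begin{itemize}
\item[(i)] The conclusion of Theorem \ref{t:main}(i) holds at $p$.
\item[(ii)] If $S_p$ is not a multiple of a plane, a neighborhood of $p$ in $G_j$ lies in an $(m-2)$-dimensional $C^{1,\kappa/2}$ submanifold.
\item[(iii)] If $S_p=Q\llbracket\pi_p\rrbracket$, then $\int_{\Bb_r(p)}|\vec T-\vec\pi_p|^2d\|T\|\le Cr^{m+\kappa}$ for small $r$. Moreover a neighborhood of $p$ in $G_j$ lies in an $m$-dimensional $C^{1,\kappa/2}$ submanifold tangent to $\pi_p$ at $p$.
\end{itemize}
\end{theorem}

\section{Mass ratios near a spine}

The key estimate needs no smallness assumption and no graphical approximation.

\begin{proposition}\label{p:integer}
Let $T$ be semicalibrated by $\omega$, with $\Lip(\omega)\le L\le1$, $\partial T\res\Bb_4=0$ and $\|T\|(\Bb_4)\le M$. Let $V$ be a subspace with orthonormal basis $e_1,\dots,e_{m-2}$. Write $p=y+z$ with $y\in V$ and $z\in V^\perp$, and set
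\[
\mathfrak e=L+|z^\perp|^2+\sum_i|e_i^\perp|^2,\qquad W=\int_{\Bb_4}\mathfrak e\,d\|T\| .
\]
Then $\dist(c_m\int\phi\,d\|T\|,\Z)\le C(m,n,M)\,W$.
\end{proposition}

\begin{proof}
Define $J:V^\perp\to V^\perp$ by $\langle Jv,v'\rangle=\omega_0(e_1,\dots,e_{m-2},v,v')$, where $\omega_0$ is the value of $\omega$ at the origin. It is skew and $\|J\|\le1$. Put $\rho=|z|$, $\hat z=z/\rho$ and $\lambda=\langle J\hat z,d\hat z\rangle$. Let $\Pi(p)=(y,\rho)$ and $\mathcal D=\{|y|<1,\ 1<\rho<2\}\subset\R^{m-1}$.

\emph{Step 1: pointwise estimates.} Let $\mathbf J\Pi$ be the Jacobian of $\Pi$ along $T$. Where it is nonzero, let $\tau$ be the unit vector orienting the slices of $T$ by $\Pi$. It is tangent to $T$ and orthogonal to $V$ and $\hat z$. We claim that, $\|T\|$-a.e.\ on $\Pi^{-1}(\mathcal D)$,
\begin{equation}\label{e:pointwise}
1-\mathbf J\Pi\le C\mathfrak e,\qquad1-\langle J\hat z,\tau\rangle\le C\mathfrak e,\qquad|d\lambda(v,v')|\le C\mathfrak e
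\end{equation}
for unit tangent vectors $v,v'$. We may assume that $\mathfrak e$ is small.

The first estimate holds because $(\mathbf J\Pi)^2=\det(\Id-G)$, where $G$ is the Gram matrix of $e_1^\perp,\dots,e_{m-2}^\perp,\hat z^\perp$. Next, $\vec T$ is within $C\mathfrak e^{1/2}$ of $\xi=e_1\wedge\dots\wedge e_{m-2}\wedge\hat z\wedge\tau$. The function $1-\omega_0$ is smooth and nonnegative on the oriented Grassmannian, so its square root is Lipschitz. At $\vec T$ it is at most $CL$. Hence $1-\omega_0(\xi)\le C\mathfrak e$, which is the second estimate.

It follows that $|J\tau+\hat z|^2\le2(1-\langle J\hat z,\tau\rangle)\le C\mathfrak e$. Now $d\lambda(v,v')=2\langle J\,d\hat z(v),d\hat z(v')\rangle$ and $d\hat z(\tau)=\tau/\rho$. For unit tangent vectors $v\perp\tau$ we have $|d\hat z(v)|\le C\mathfrak e^{1/2}$. Also $\langle J\tau,d\hat z(v)\rangle=\langle J\tau+\hat z,d\hat z(v)\rangle$. These facts give the third estimate.

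\emph{Step 2: closed curves.} Let $\Gamma$ be a closed curve of length $\ell$ in the unit sphere of $V^\perp$, parametrized by arc length. Put $\delta=\oint(1-\langle J\Gamma,\Gamma'\rangle)$. We claim that
\begin{equation}\label{e:loop}
\dist(\ell,2\pi\Z)\le(1+2\ell)\delta .
\end{equation}
Let $c_\nu$, for $\nu\in\frac{2\pi}\ell\Z$, be the Fourier coefficients of $\Gamma$ in an orthonormal basis, and let $d_\nu=|\nu|-1$. We have $\sum|c_\nu|^2=\sum\nu^2|c_\nu|^2=\ell$ and $\oint\langle J\Gamma,\Gamma'\rangle\le\sum|\nu||c_\nu|^2$. Therefore
\[
\sum d_\nu^2|c_\nu|^2\le2\delta,\qquad\Big|\sum d_\nu|c_\nu|^2\Big|=\tfrac12\sum d_\nu^2|c_\nu|^2\le\delta .
\]
Let $d_*$ be a value of $d_\nu$ of least modulus. Every other value has modulus at least $\pi/\ell$, so $\sum_{d_\nu\ne d_*}|d_\nu||c_\nu|^2\le2\ell\delta/\pi$. Thus $|d_*|\ell\le\sum|d_\nu||c_\nu|^2\le\delta+4\ell\delta/\pi$. Since $d_*\ell\in2\pi\Z-\ell$, this proves \eqref{e:loop}.

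\emph{Step 3: slicing.} For a.e.\ $t=(y,\rho)\in\mathcal D$, the slice $S_t=\langle T,\Pi,t\rangle$ is an integral $1$-cycle. Put
\[
\delta(t)=\int(1-\langle J\hat z,\tau\rangle)\,d\|S_t\|,\qquad g(t)=S_t(\lambda)=\frac{\Mb(S_t)-\delta(t)}\rho .
\]
The coarea formula and \eqref{e:pointwise} give $\int_{\mathcal D}\Mb(S_t)\le M$ and $\int_{\mathcal D}\delta\le CW$. For an $(m-2)$-form $\chi$ with compact support in $\mathcal D$, we have
\[
\Big|\int g\,d\chi\Big|=|T(\Pi^*d\chi\wedge\lambda)|=|T(\Pi^*\chi\wedge d\lambda)|\le CW\|\chi\|_{C^0}.
\]
By the Poincar\'e inequality in $BV$, there is a constant $\bar g$ with $\int_{\mathcal D}|g-\bar g|\le CW$.

Choose $t$ with $\Mb(S_t)\le CM$ and $\delta(t)+|g(t)-\bar g|\le CW$. Decompose $S_t$ into closed curves whose lengths add up to $\Mb(S_t)$ \cite[4.2.25]{Fed}, and apply \eqref{e:loop} to each. We obtain $|\bar g-2\pi k|\le CW$ for some integer $k$. For any bounded function $\chi(y,\rho)$ supported in $\mathcal D$, the coarea formula and \eqref{e:pointwise} now give
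\begin{equation}\label{e:annulus}
\int\chi\,d\|T\|=2\pi k\int\chi\,\rho\,d\rho\,dy+O(W\|\chi\|_\infty).
\end{equation}

\emph{Step 4: the region near $V$.} Regard $\phi$ as a function of $(y,\rho)$. Fix $\chi_0\in C_c^\infty(1,2)$ with $\int\chi_0\rho\,d\rho=1$, and set
\[
\chi(y,\rho)=\chi_0(\rho)\int_0^\infty\phi(y,t)\,t\,dt,\qquad\zeta(y,\rho)=\int_0^1(\phi-\chi)(y,\rho t)\,t\,dt .
\]
Then $\zeta$ is a $C^1$ function of $(y,\rho^2)$, it vanishes for $|y|\ge1$ and for $\rho\ge2$, and $2\zeta+\rho\partial_\rho\zeta=\phi-\chi$. We compute
\[
\dv_{\vec T}(\zeta z)=\zeta\Big(2+\sum_i|e_i^\perp|^2\Big)+\frac{\partial_\rho\zeta}\rho\big(\rho^2-|z^\perp|^2\big)-\sum_i\partial_{y_i}\zeta\,\langle e_i^\perp,z^\perp\rangle=\phi-\chi+O(\mathfrak e).
\]
By \eqref{e:var} and \eqref{e:annulus}, $\int\phi\,d\|T\|=\int\chi\,d\|T\|+O(W)=k\int_{\R^m}\phi+O(W)$.
\end{proof}

\section{Proof of Theorem \ref{t:cones}}

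Let $p_0,\dots,p_{m-2}$ be $(\rho,r)$-independent points of $\spt T\cap\Bb_1$, and let $V$ be spanned by the vectors $p_l-p_0$. We have $(p_l-p_0)^\perp=(q-p_0)^\perp-(q-p_l)^\perp$ at every $q$. So Proposition \ref{p:integer}, applied to $T_{p_0,r}$, and \eqref{e:pinch} give
\[
\dist(\Nc(p_0,r),\Z)\le C(\rho)\sum_l\big(\Nc(p_l,32r)-\Nc(p_l,r)\big).
\]
If $t\ge\alpha$ is close enough to $\alpha$, then $t-\alpha\le\dist(t,\Z)$. So Lemma \ref{l:decay} applies with $k=m-2$ and proves the first assertion.

Let $p\in G_j$. Since $T$ has no boundary in $\Bb_2$, Cartan's formula and \eqref{e:pinch} give
\[
|r\partial_rT_{p,r}(\chi)|=|T_{p,r}(\iota_qd\chi)|\le\|d\chi\|_{C^0}\int_{\Bb_1}|q^\perp|\,d\|T_{p,r}\|(q)\le Cr^\kappa\|d\chi\|_{C^0}.
\]
Integrating in $r$ proves (i). If $S_p=Q\llbracket\pi_p\rrbracket$ and $\chi$ is the constant form dual to $\vec\pi_p$, then
\[
\tfrac12\int\phi|\vec T-\vec\pi_p|^2d\|T_{p,r}\|=\int\phi\,d\|T_{p,r}\|-T_{p,r}(\phi\chi)=O(r^\kappa).
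\]
This is the estimate in (iii).

Given finitely many smooth $(m+1)$-forms $\chi_a$ supported in $\Bb_1$, define
\[
L_{p,r}(v)=\big(T_{p,r}(\iota_v\chi_a)\big)_a,\qquad L_p(v)=\big(S_p(\iota_v\chi_a)\big)_a .
\]
These maps satisfy the hypotheses of Lemma \ref{l:whitney} on $G_j$. The first follows from (i) and the second from the mass bound. The third follows from $|\iota_v\chi_a(\vec T)|\le C|v^\perp|$ and \eqref{e:pinch} at the two points.

If $S_p(\iota_v\chi)=0$ for all $\chi$, then the cone $S_p$ is invariant under translations along $v$. An area-minimizing cone which is invariant along $m-1$ directions is a multiple of a plane. So, for a given $p$, we can choose the $\chi_a$ so that $\dim\ker L_p\le m-2$ in case (ii), and $\ker L_p=\pi_p$ in case (iii). Lemma \ref{l:whitney} completes the proof. \qed

\part{Flat singular points}\label{pt:flat}

\section{Main result and reduction}

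It remains to treat the singular points of $G_j$ whose tangent cone is flat. We work in the following setting.

\begin{assumption}\label{a:flat}
Let $\mu\in(0,\frac14]$ and $\eps>0$. The current $T$ has bounded support, is semicalibrated by $\omega$ with $\Lip(\omega)\le1$, and satisfies \eqref{e:cyl} and $\eb(B_4)\le\eps$. The set $A\subset B_{1/2}$ is Borel. For each $x\in A$ there are a singular point $p_x\in\mathbf p^{-1}(x)$ and an oriented plane $\pi_x$ such that, for all $s\le1$,
\[
\spt T\cap\Cb_s(x)\subset\Bb_{2s}(p_x),\qquad\int_{\Cb_s(x)}|\vec T-\vec\pi_x|^2d\|T\|\le s^{m+4\mu}.
\]
\end{assumption}

\begin{theorem}\label{t:flat}
Suppose Assumption \ref{a:flat} holds with $\eps$ small, depending on $m,n,Q,\mu$. Then, up to a set of Hausdorff dimension at most $m-3$, the set $A$ is covered by countably many $(m-2)$-dimensional submanifolds of $\R^m$, each of class $C^{1,\kappa}$ for some $\kappa>0$.
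\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}, given Theorem \ref{t:flat}]
By Theorem \ref{t:cones} we need only consider the singular points $p\in G_j$ with $S_p=Q\llbracket\pi_p\rrbracket$. They split into countably many Borel sets $Z$ on which $Q$ is constant, $\pi_p$ varies by at most $\frac1{100}$, and, for some $r_0>0$,
\[
\dist(q,p+\pi_p)\le\tfrac1{100}|q-p|\qquad\text{for all }p\in Z,\ q\in\spt T\cap\Bb_{r_0}(p).
\]
Fix $p_0\in Z$ and rotate so that $\pi_{p_0}=\pi_0$. For small $t$, the restriction of $T_{p_0,t}$ to $\Cb_4\cap\{|q-\mathbf p(q)|<1\}$ satisfies Assumption \ref{a:flat}. Here $\mu=1/(4j)$, and $A$ is the projection of the rescaled set $Z\cap\Bb_{t/2}(p_0)$. By Theorem \ref{t:cones}(iii), the points $p_x$ lie on the graph of a $C^{1,1/(2j)}$ function. So the covering of $A$ given by Theorem \ref{t:flat} lifts to $Z\cap\Bb_{t/2}(p_0)$. Countably many such balls cover $Z$.
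\end{proof}

From now on, constants depend on $m,n,Q,\mu$ unless stated otherwise. We sum over repeated indices, and quadratic expressions in a $Q$-valued map are summed over its sheets.

\section{The first order system}

For an $n\times m$ matrix $P$, let $\xi(P)=\bigwedge_j(e_j+Pe_j)$ and $\mathcal A(P)=|\xi(P)|=\det(\Id+P^TP)^{1/2}$. Set
\[
\Phi(p,P)=\mathcal A(P)-\omega_p(\xi(P))\ge0 .
\]
This function is smooth in $P$, and its derivatives in $P$ are Lipschitz in $p$. Let $a=(\Id+P^TP)^{-1}$ and $b=\mathcal A(P)(\Id+PP^T)^{-1}$. For a matrix $M$ with columns $M_j$, direct differentiation gives
\[
D^2\mathcal A(P)[M,M]=a^{jk}\langle bM_k,M_j\rangle+\mathcal A(P)\big((\tr B)^2-\tr(B^2)\big),\qquad B=aP^TM .
\]
The last term is a linear combination of $2\times2$ minors of $M$, and so is the Hessian of $P\mapsto\omega_p(\xi(P))$. Hence
\begin{equation}\label{e:hess}
D_P^2\Phi(p,P)[M,M']=\big\langle a^{jk}bM_k-\Lambda^{jk}M_k,\,M'_j\big\rangle,\qquad\Lambda^{jk}=-\Lambda^{kj}=-(\Lambda^{jk})^T .
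\end{equation}
The coefficients $(a,b,\Lambda)$ are Lipschitz in $(p,P)$ for bounded $P$.

Let $(a,b,\Lambda)$ now be Lipschitz functions of $y\in\R^m$ with these symmetries, and let $v$ be a Lipschitz $Q$-valued map. Define, sheet by sheet, the \emph{residual}
\[
\Rc^j=a^{jk}b\,\partial_kv-\Lambda^{jk}\partial_kv,
\]
and put $\mathfrak d=a^{jk}\langle b\,\partial_kv,\partial_jv\rangle$. The graph of $v$ has no interior boundary \cite[Theorem 2.1]{DS15}. So for compactly supported Lipschitz matrix fields $\chi^{jk}=-\chi^{kj}$,
\begin{equation}\label{e:null}
\int\langle\partial_jv,\chi^{jk}\partial_kv\rangle=-\int\langle v,\partial_j\chi^{jk}\partial_kv\rangle .
\end{equation}

\begin{lemma}
For compactly supported Lipschitz functions $\zeta$ and vector fields $X$,
\begin{align}
\Big|\int\zeta\mathfrak d+a^{jk}\langle b\,\partial_kv,v\rangle\partial_j\zeta\Big|&\le C\int|\Rc||D(\zeta v)|+|D\Lambda||\zeta||v||Dv|,\label{e:outer}\\
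\Big|\int2a^{jk}\langle b\,\partial_kv,\partial_lv\rangle\partial_jX^l-\mathfrak d\dv X\Big|&\le C\int|\Rc||Dv||DX|+|D\Lambda||X||Dv|^2.\label{e:inner}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{e:outer}, pair $\Rc^j$ with $\partial_j(\zeta v)$ and use \eqref{e:null} with $\chi=\zeta\Lambda$.

For \eqref{e:inner}, pair $\Rc^j$ with $2\partial_lv\,\partial_jX^l-\partial_jv\dv X$. By \eqref{e:null}, the $2$-forms $w^{\alpha\beta}=\sum_idv_i^\alpha\wedge dv_i^\beta$ are exact. So $\partial_lw_{jk}+\partial_jw_{kl}+\partial_kw_{lj}=0$ in the sense of distributions. Testing this identity with $X^l\Lambda^{jk}_{\alpha\beta}$ gives
\[
\Big|\int2\langle\Lambda^{jk}\partial_kv,\partial_lv\rangle\partial_jX^l-\langle\Lambda^{jk}\partial_kv,\partial_jv\rangle\dv X\Big|\le C\int|D\Lambda||X||Dv|^2,
\]
and \eqref{e:inner} follows.
\end{proof}

\subsection{Constant coefficients}
Suppose the coefficients are constant. Given a center $x$, the substitutions $y\mapsto x+a^{1/2}y$ and $v\mapsto b^{1/2}v$ reduce to $x=0$, $a=\Id$ and $b=\Id$, and they preserve the symmetries of $\Lambda$. We call these \emph{normalized coordinates}. In our applications $P$ is small, so the substitutions are close to isometries. In normalized coordinates, with $\phi$ and $\psi$ evaluated at $y/r$, set
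\begin{gather*}
H=r^{-m}\!\int\psi|v|^2,\qquad F=r^{-m}\!\int\psi\langle v,y\cdot Dv\rangle,\qquad G=r^{-m}\!\int\psi|y\cdot Dv|^2,\\
D=r^{2-m}\!\int\phi|Dv|^2,\qquad I=\frac DH,\qquad\Err=r^{2-m}\!\int_{B_r}|\Rc|\Big(|Dv|+\frac{|v|}r\Big).
\end{gather*}
Scaling gives $\dot H=2F$. Taking $\zeta=\phi$ and $X=\phi y$ in the lemma gives $|F-D|+|\dot D-2G|\le C\Err$. Therefore, where $H>0$,
\begin{equation}\label{e:freq}
\dot I=\frac2{r^mH}\int\psi|y\cdot Dv-Iv|^2+O\Big(\frac{(1+I)\Err}H\Big),\qquad\frac{\dot H}H=2I+O\Big(\frac{\Err}H\Big).
\end{equation}
Since $\psi^2\le8\phi$, we have $F(r)^2\le CD(r)H(2r)$. Hence
\begin{equation}\label{e:cacc}
D(r)\le CH(2r)+C\Err(r).
\end{equation}

The next lemma is the linear counterpart of Proposition \ref{p:integer}.

\begin{lemma}\label{l:cyl}
Suppose the coefficients are constant and normalized, and the quadratic form \eqref{e:hess} is nonnegative. Let $V\subset\R^m$ be a subspace of dimension $m-2$, and let $z$ be the component of $y$ in $V^\perp$. For each $\alpha\ge0$,
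\[
D(1)-\alpha H(1)\le C(\alpha)\int_{B_1}|D_Vv|^2+|z\cdot Dv-\alpha v|^2+|\Rc|^2+|\Rc||Dv| .
\]
\end{lemma}

\begin{proof}
Rotate so that $z=(y_1,y_2)$. Put $J=\Lambda^{12}$ and $\mathfrak f=|D_Vv|+|\Rc|$. The matrix $J$ is skew, and nonnegativity of \eqref{e:hess} gives $\|J\|\le1$. The equations $\partial_jv=\Lambda^{jk}\partial_kv+\Rc^j$ give
\[
\partial_1v=J\partial_2v+O(\mathfrak f),\qquad\partial_2v=-J\partial_1v+O(\mathfrak f),\qquad\sum_{k\le2}\Lambda^{jk}\partial_kv=O(\mathfrak f)\quad(j\ge3).
\]
By the last of these,
\[
|Dv|^2=\langle\partial_jv,\Lambda^{jk}\partial_kv+\Rc^j\rangle=2\langle\partial_1v,J\partial_2v\rangle+O(\mathfrak f^2+|\Rc||Dv|).
\]
Let $\partial_\vartheta=y_1\partial_2-y_2\partial_1$. Then \eqref{e:null} gives
\[
D(1)-\alpha H(1)=\int\psi\langle v,J\partial_\vartheta v-\alpha v\rangle+O\Big(\int_{B_1}\mathfrak f^2+|\Rc||Dv|\Big).
\]

On each orbit of $\partial_\vartheta$ the weight $\psi$ is constant, and $v$ decomposes into Lipschitz loops of periods $2\pi l$ with $l\le Q$ \cite[Propositions 1.2 and 1.5]{DS11}. Their Fourier frequencies $\nu$ lie in $\frac1{Q!}\Z$. Let $g>0$ be the distance from $\alpha$ to the next larger element of $\frac1{Q!}\Z$. For every eigenvalue $\sigma\in[-1,1]$ of the Hermitian matrix $iJ$,
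\[
\nu\sigma-\alpha\le g^{-1}(\nu-\alpha\sigma)^2 .
\]
Indeed, the left side is nonpositive if $|\nu|\le\alpha$. Otherwise it is at most $|\nu|-\alpha$, and $g\le|\nu|-\alpha\le|\nu-\alpha\sigma|$. By Parseval's identity,
\[
\int\psi\langle v,J\partial_\vartheta v-\alpha v\rangle\le g^{-1}\int\psi|\partial_\vartheta v+\alpha Jv|^2 .
\]
Finally, the first two equations above give $\partial_\vartheta v+\alpha Jv=-J(z\cdot Dv-\alpha v)+O(\mathfrak f)$.
\end{proof}

\section{Stopping scales}

Suppose Assumption \ref{a:flat} holds. Fix $\delta=\delta(m,n,Q)$ so that the map $f$ of Theorem \ref{t:approx}(a) has $\Lip(f)\le1$, and let $K$ be the corresponding set. Put
\[
\bar f=\frac1Q\sum_if_i,\qquad\bar p(y)=(y,\bar f(y)),\qquad u=\sum_i\llbracket f_i-\bar f\rrbracket .
\]
We first choose $s_0$ small, and then $\eps$. For $y\in B_1$ and $s\le s_0$ define
\[
\sigma(y,s)=s+\min_\pi\Big(s^{-m}\int_{\Cb_s(y)}|\vec T-\vec\pi|^2d\|T\|\Big)^{1/2},\qquad\ell(y)=\sup\{s\le s_0:\sigma(y,s)>s^\mu\},
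\]
with $\sup\emptyset=0$. By taking $\eps$ small we make $\sup\ell$ as small as we like. The minimum of the integral is monotone in $s$. So $\sigma(y,s)\le s^\mu$ for $s\ge\ell(y)$, with equality at $s=\ell(y)$ if $\ell(y)>0$.

Since $\|T\|(\Cb_s(y))\ge Q|B_s|$, optimal planes of nested cylinders of comparable sizes differ by at most $C\sigma$, evaluated at the larger cylinder. Summing over dyadic scales, we see that for $s\ge\ell(y)$ an optimal plane is the graph of a matrix $P(y,s)$ with $|P(y,s)|\le Cs_0^\mu$. It follows that $\|T\|(\Cb_s(y))\le Cs^m$. Also,
\begin{equation}\label{e:tilt}
|P(y',s')-P(y,s)|\le Cs^\mu\qquad\text{if }\ \ell(y)\le s,\quad\ell(y')\le s'\le s,\quad|y-y'|\le s\le s_0/2 .
\end{equation}

If $x\in A$ and $|y-x|\le100s$, then $\sigma(y,s)\le Cs^{2\mu}\le s^\mu$. Hence
\begin{equation}\label{e:nearA}
\ell(y)\le|y-x|/100\qquad\text{for all }x\in A .
\end{equation}
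The slopes $P(x,s)$ converge to the slope $P_x$ of $\pi_x$, and $\Phi(p_x,P_x)=0$. By \eqref{e:tilt}, $|P_x-P_{x'}|\le C|x-x'|^\mu$.

\begin{lemma}\label{l:bad}
There is $\nu\in(0,\mu/2]$ such that, for $\ell(y)\le s\le s_0/8$,
\[
s^{-m}\|T\|\big((B_s(y)\setminus K)\times\R^n\big)+\fint_{B_s(y)}|Df-P(y,s)|^4\le Cs^{2\nu}\sigma(y,8s)^2 .
\]
Consequently $\fint_{B_s(y)}|Df-P(y,s)|^2\le C\sigma(y,8s)^2$.
\end{lemma}

\begin{proof}
Let $\pi$ be the plane with slope $P(y,s)$. Cover $\spt T\cap\Cb_{3s}(y)$ by boundedly many balls of radius $s$. Lemma \ref{l:RH} gives
\begin{equation}\label{e:four}
s^{-m}\int_{\Cb_{3s}(y)}|\vec T-\vec\pi|^4d\|T\|\le C\sigma(y,8s)^{2+2\gamma}\le Cs^{2\nu}\sigma(y,8s)^2,\qquad\nu=\gamma\mu .
\end{equation}
Let $\mathcal B=\{|\vec T-\vec\pi_0|^2>\delta/(8Q)\}$. For small $s_0$ we have $|\vec T-\vec\pi|\ge c$ on $\mathcal B$, so \eqref{e:four} bounds $s^{-m}\|T\|(\mathcal B\cap\Cb_{3s}(y))$. From the two formulas for $\eb$, every Borel set $B$ satisfies
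\begin{equation}\label{e:eB}
\eb(B)\le\tfrac\delta8|B|+4\|T\|(\mathcal B\cap(B\times\R^n)).
\end{equation}

Each point of $B_s(y)\setminus K$ lies in a ball $B$ with $\eb(B)\ge\frac\delta2|B|$. Its radius is less than $s$, because larger balls meeting $B_s(y)$ satisfy $\eb(B)\le C(s_0^{2\mu}+\eps s_0^{-m})|B|$. By \eqref{e:eB} and Vitali's covering lemma, $|B_s(y)\setminus K|\le C\|T\|(\mathcal B\cap\Cb_{3s}(y))$. Applying \eqref{e:eB} to $B_s(y)\setminus K$ then bounds the mass over this set. The integrals of $Df-P(y,s)$ are estimated using $T=\Gb_f$ over $K$ and $\Lip(f)\le1$ elsewhere.
\end{proof}

In particular, $K$ has density $1$ at each $x\in A$. So Assumption \ref{a:flat} and the continuity of $f$ give $\bar p(x)=p_x$ and $u(x)=Q\llbracket0\rrbracket$.

The semicalibration enters as follows. At a.e.\ $y\in K$, each $Df_i$ is a zero of the nonnegative function $\Phi((y,f_i),\cdot)$. Hence
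\begin{equation}\label{e:first}
D_P\Phi((y,f_i),Df_i)=0 .
\end{equation}
Thus $|D_P\Phi(\bar p(y),Df_i)|\le C|u|$. Subtract these relations for two sheets, expand around $P$, and average over the second sheet. We find that the residual of $u$, with coefficients evaluated at any $(p,P)$ with $|P|\le1$, satisfies
\begin{equation}\label{e:resid}
|\Rc|\le C\Big(|u|+\big(|p-\bar p(y)|+|Df-P|\big)|Du|+\mathbf 1_{K^c}\Big)\qquad\text{a.e.}
\end{equation}

Put $\varsigma(y,s)=(\fint_{B_s(y)}|Du|^2)^{1/2}$. The next lemma gives a log-Lipschitz bound for the tilt as long as $\varsigma$ is negligible.

\begin{lemma}\label{l:loglip}
If $s>0$ and $\ell(y)\le s\le t\le s_0/8$, then
\[
\frac{\sigma(y,s)}s\le C\Big(t^{\mu-1}+\log\frac ts+\sup_{s\le r\le t}\frac{\varsigma(y,r)}r\Big).
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth, compactly supported map of $y$ into $\R^n$. By \eqref{e:first}, the integral $\int\sum_iD\mathcal A(Df_i)\cdot D\zeta$ differs from $\Gb_f(d\zeta^\alpha\wedge\iota_{e_{m+\alpha}}\omega)$ by at most $C\int_{K^c}|D\zeta|$. Since $\Gb_f$ has no interior boundary and $\omega$ is Lipschitz, we obtain
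\begin{equation}\label{e:mse}
\Big|\int\sum_iD\mathcal A(Df_i)\cdot D\zeta\Big|\le C\int|\zeta|+C\int_{K^c}|D\zeta| .
\end{equation}

Omit $y$ from the notation. Let $a,b$ be the coefficients at $P_*=P(y,s)$. The ellipsoid $U_r=y+ra^{1/2}B_1$ lies between $B_{r/2}(y)$ and $B_r(y)$. Let $\Psi(r)$ be the $L^2$ mean oscillation of $D\bar f$ on $U_r$. For $r\in[s,t]$, write $P=P(y,r)$ and expand, using \eqref{e:tilt}:
\[
\frac1Q\sum_iD\mathcal A(Df_i)=D\mathcal A(P)+D^2\mathcal A(P_*)[D\bar f-P]+O\big(|Df-P|^2+r^\mu|Df-P|\big).
\]
The constant terms, and the part of $D^2\mathcal A(P_*)$ made of minors, integrate to zero against $D\zeta$. So \eqref{e:mse}, Lemma \ref{l:bad} and the Poincar\'e inequality give
\[
\Big|\fint_{U_r}a^{jk}\langle b\,\partial_k\bar f,\partial_j\zeta\rangle\Big|\le C\big(r+r^\nu\sigma(8r)\big)\Big(\fint_{U_r}|D\zeta|^2\Big)^{1/2},\qquad\zeta\in W_0^{1,2}(U_r).
\]

Let $h$ solve $a^{jk}\partial_{jk}h=0$ in $U_r$ with boundary values $\bar f$. Taking $\zeta=\bar f-h$ shows that $(\fint_{U_r}|D\bar f-Dh|^2)^{1/2}\le C(r+r^\nu\sigma(8r))$. In normalized coordinates the components of $Dh$ are harmonic. Expansion in harmonic polynomials shows that their mean oscillation on $U_{r/2}$ is at most half of that on $U_r$. Hence
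\[
\Psi(r/2)\le\tfrac12\Psi(r)+C\big(r+r^\nu\sigma(8r)\big).
\]
Using the plane whose slope is the mean of $D\bar f$ on $U_r$, and Lemma \ref{l:bad}, we also have
\[
\sigma(r/2)\le C\big(\Psi(r)+\varsigma(r)+r+r^\nu\sigma(8r)\big),\qquad\Psi(t)\le Ct^\mu .
\]

Let $r_j=2^{-j}t$, let $J$ be the last index with $r_J\ge s$, and let $M=\max_{-3\le j\le J}\sigma(r_j)/r_j$. Iterating the inequality for $\Psi$ gives $\Psi(r_j)/r_j\le C(t^{\mu-1}+j+t^\nu M)$. The inequality for $\sigma$ then gives
\[
M\le C\Big(t^{\mu-1}+J+\max_{0\le j\le J}\frac{\varsigma(r_j)}{r_j}\Big)+Ct^\nu M .
\]
The last term is absorbed if $s_0$ is small. Since $\sigma(s)\le C\sigma(r_J)$, the lemma follows.
\end{proof}

\begin{lemma}[Splitting]\label{l:split}
There are $\Gamma\ge10$ and $c>0$ such that, if $\ell=\ell(y)>0$, then
\begin{itemize}
\item[(a)] $\int_{B_{\Gamma\ell}(y)}|Du|^2\ge c\,\ell^{m+2\mu}$;
\item[(b)] $\int_{B_{\ell/4}(y')}(|u|^2+\ell^2|Du|^2)\ge c\,\ell^{m+2+2\mu}$ for every $y'\in B_{2\ell}(y)$.
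\end{itemize}
\end{lemma}

\begin{proof}
Lemma \ref{l:loglip} with $s=\ell$ and $t=\Gamma\ell$ gives
\[
\ell^\mu\le C\big(\Gamma^{\mu-1}\ell^\mu+\ell\log\Gamma+\Gamma^{m/2}\varsigma(y,\Gamma\ell)\big).
\]
This proves (a), once $\Gamma$ is fixed large and $\sup\ell$ is small.

For (b), we may assume that the integral is at most $\ell^{m+2+2\mu}$. Let $v=\ell^{-1-\mu}u(y'+\ell\,\cdot)$. Freeze the coefficients at $(\bar p(y),P(y,10\Gamma\ell))$ and use normalized coordinates. By Lemma \ref{l:bad} and the Poincar\'e inequality for $|v|$, the map $v$ is bounded in $W^{1,2}(B_{8\Gamma})$. By \eqref{e:resid} and Lemma \ref{l:bad}, $\Err(r)\le C\ell^\nu$ for $r\in[\frac18,8\Gamma]$.

Part (a) gives $D(4\Gamma)\ge c$. So \eqref{e:cacc} gives $H(8\Gamma)\ge c$, and hence $I(8\Gamma)\le C$. Integrate \eqref{e:freq} downwards from $r=8\Gamma$. As long as $r\ge\frac18$ and $H\ge\ell^{\nu/2}$, we get $I\le C$ and then $H\ge c$, with constants independent of $\ell$. Since $\ell$ is small, this continues down to $r=\frac18$. The bound $H(\frac18)\ge c$ implies (b).
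\end{proof}

\begin{proposition}\label{p:resid}
Let $y\in B_{3/4}$ and $s\le s_0/(100\Gamma)$, and suppose $\ell\le s$ on $B_s(y)$. Let the coefficients be evaluated at a possibly variable $(p,P)$ with $|P|\le1$, which stays within $C_1s^\mu$ of $(\bar p(y),P(y,s))$ on $B_s(y)$. Then, with $C$ depending also on $C_1$,
\[
\int_{B_s(y)}|\Rc|^2\le C\int_{B_s(y)}|u|^2+Cs^{2\nu}\int_{B_{2\Gamma s}(y)}|Du|^2 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:bad} and Lebesgue's theorem, $Du=0$ a.e.\ on $\{\ell=0\}$. So $\Rc=0$ a.e.\ there. By Vitali's lemma there are disjoint balls $B_{\Gamma\ell_j}(y_j)$, with $y_j\in B_s(y)$ and $\ell_j=\ell(y_j)>0$, such that the balls $B'_j=B_{5\Gamma\ell_j}(y_j)$ cover the rest of $B_s(y)$. Let $P_j=P(y_j,5\Gamma\ell_j)$. We have $|Du|\le C|Df-P_j|$. So \eqref{e:tilt} and \eqref{e:resid} give, on $B_j'\cap B_s(y)$,
\[
|\Rc|^2\le C\big(|u|^2+s^{2\mu}|Du|^2+|Df-P_j|^4+\mathbf 1_{K^c}\big).
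\]
By Lemmas \ref{l:bad} and \ref{l:split}(a), the integral over $B'_j$ of the last two terms is at most
\[
C\ell_j^{m+2\mu+2\nu}\le Cs^{2\nu}\int_{B_{\Gamma\ell_j}(y_j)}|Du|^2 .
\]
Summing over $j$ finishes the proof.
\end{proof}

\section{Unique continuation}

\begin{proposition}\label{p:ucp}
At no point $x\in A$ does $\int_{B_r(x)}(|u|^2+|Du|^2)$ vanish to infinite order as $r\downarrow0$.
\end{proposition}

In this section we use normalized coordinates for the coefficients at $(p_x,P_x)$, and write $r=|y|$. The balls of the previous section are comparable to balls in these coordinates, with ratio close to $1$. For a large parameter $\tau$, define the radial functions
\[
\theta=\tau^{2-r^\nu}\in[\tau,\tau^2],\qquad w=-\frac{\dot\theta}{\theta^2}=\frac{\nu r^\nu\log\tau}\theta,
\]
and let $\lambda>0$ solve $\dot\lambda=-(2\theta+m-2)\lambda$. We have $w\le1$, $|\dot\theta|\le\theta\log\tau$ and $|\dot w|\le\theta w$.

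\begin{lemma}[Carleman estimate]\label{l:carleman}
Let $(a,b,\Lambda)$ be bounded and locally Lipschitz on $B_R\setminus\{0\}$, with $a$ and $b$ uniformly positive. Suppose
\begin{equation}\label{e:coeff}
|a-\Id|+r|D(a,b,\Lambda)|\le\epsilon_\tau:=C_1r^\mu\log\tau .
\end{equation}
If $R$ is small and $\tau$ is large, depending on these bounds, then every Lipschitz $Q$-valued map $v$ with compact support in $B_R\setminus\{0\}$ satisfies
\[
\int\lambda w\Jc^2\le C\int\frac\lambda w|\Rc|^2,\qquad\Jc=|Dv|+\frac{\theta|v|}r .
\]
\end{lemma}

\begin{proof}
Let $\varrho=\langle ay,y\rangle/r^2$ and $Y=ay/\varrho$. Then $\langle Y,y\rangle=r^2$ and $|DY-\Id|+r|D\varrho|\le C\epsilon_\tau$. For radial $\zeta$ we have $aD\zeta=\dot\zeta\varrho Y/r^2$. Put
\[
\mathfrak h=\frac\varrho{r^2}\langle bv,v\rangle,\qquad\mathfrak k=\frac\varrho{r^2}\langle bv,\partial_Yv\rangle,\qquad\mathfrak g=\frac\varrho{r^2}\langle b\,\partial_Yv,\partial_Yv\rangle .
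\]
Let $\beta(r)=\int_r^R\lambda(s)\,ds/s$. Since $r\partial_r(\lambda/\theta)\le-\lambda$, we have $\beta\le\lambda/\theta$. The function $\zeta=\lambda-(m-2)\beta$ satisfies $\dot\zeta=-2\theta\lambda$.

Write $\approx$ for equality up to $C\int\lambda(\epsilon_\tau\theta^{-1}\Jc^2+|\Rc|\Jc)$. We use \eqref{e:inner} with $X=\beta Y$, then \eqref{e:outer} with $\zeta$, and then $\int\dv(\theta\lambda\mathfrak hY)=0$. They give, in this order,
\[
\int\zeta\mathfrak d-2\lambda\mathfrak g\approx0,\qquad\int\zeta\mathfrak d-2\theta\lambda\mathfrak k\approx0,\qquad\int\lambda\big((\dot\theta-2\theta^2)\mathfrak h+2\theta\mathfrak k\big)\approx0 .
\]
Subtracting the first and third relations from the second, we get
\[
\int2\lambda(\mathfrak g-2\theta\mathfrak k+\theta^2\mathfrak h)+\lambda w\theta^2\mathfrak h\approx0 .
\]
The bracket is a square, so this bounds $\int\lambda w\theta^2|v|^2/r^2$ by the error. Next, \eqref{e:outer} with the function $\lambda w$ gives
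\[
\int\lambda w|Dv|^2\le C\int\lambda w\Big(\frac{\theta|v||Dv|}r+|\Rc|\Jc\Big).
\]
Together these yield $\int\lambda w\Jc^2\le C\int\lambda(\epsilon_\tau\theta^{-1}\Jc^2+|\Rc|\Jc)$. Since $\epsilon_\tau/\theta\le CR^{\mu-\nu}w$, the first term is absorbed when $R$ is small. Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ucp}]
Suppose the integral vanishes to infinite order. Fix an integer $k\ge3$ with $k\nu\ge2$, and let $N=2k(m+5)$. Say that $\mathrm V(R,\tau)$ holds if
\[
\int_{B_s}(|u|^2+|Du|^2)\le(s/\tau)^N\qquad\text{for all }s\le R .
\]
We will show that, for all sufficiently small $R$ and all $\tau\ge1/R$,
\begin{equation}\label{e:step}
\mathrm V(R,\tau)\ \Longrightarrow\ \mathrm V\big((1-4\eta)R,\tau^2\big),\qquad\eta=1/\log\tau .
\end{equation}

This suffices. Indeed, $\mathrm V(R,1/R)$ holds for small $R$. When we iterate \eqref{e:step}, the parameter $\eta$ is halved at each step, so the radii stay above $R/2$. Thus $u=Q\llbracket0\rrbracket$ on $B_{R/2}$. By \eqref{e:nearA} and Lemma \ref{l:split}, $\ell=0$ near $x$. Lemma \ref{l:bad} then shows that $T=Q\,\Gb_{\bar f}$ near $p_x$, and that $\bar f\in C^{1,\mu}$ by Campanato's criterion. This is impossible, because $p_x$ is singular.

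Now assume $\mathrm V(R,\tau)$. Put $R_i=(1-i\eta)R$ and $\rho(y)=|y|\tau^{-k}$. Note that $(2|y|/\tau)^N\le\rho(y)^{m+5}$.

\emph{Step 1: the stopping scales are small.} Let $0<|y|<R$ and suppose $\ell(y)>0$. Move $y$ a distance $\ell(y)$ towards the origin, to a point $y'$. By \eqref{e:nearA}, $B_{\ell(y)/4}(y')\subset B_{|y|}$. Lemma \ref{l:split}(b) gives $\ell(y)^{m+3}\le C\rho(y)^{m+5}$. Hence $\ell(y)\le\rho(y)/10$.

\emph{Step 2: the coefficients.} Let $0<|y|\le R_2$ and write $\rho=\rho(y)$. For $\rho\le s\le\eta|y|/2$, the hypothesis $\mathrm V(R,\tau)$ gives $\varsigma(y,s)\le s$. Lemma \ref{l:loglip} with $t=\eta|y|/2$ then yields
\[
\sigma(y,8\rho)/\rho\le C\big((\eta|y|)^{\mu-1}+\log\tau\big)\le C|y|^{\mu-1}\log\tau .
\]
For $y\in B_R\setminus\{0\}$, let $P(y)$ be the average of $D\bar f$ with the weight $\phi((\cdot-y)/\rho(y))$, regarded as a slope in the original coordinates. By Lemma \ref{l:bad} and \eqref{e:tilt},
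\[
|P(y)-P(y,\rho)|\le C\rho^\mu,\qquad|P(y)-P_x|\le C|y|^\mu,\qquad|DP(y)|\le C\sigma(y,8\rho)/\rho .
\]
So the coefficients evaluated at $(\bar p(y),P(y))$ satisfy \eqref{e:coeff} on $B_{R_2}$, with $C_1$ independent of $\tau$ and $R$.

Cover $B_{R_2}\setminus\{0\}$ by balls $B_{\rho(y)}(y)$ whose $2\Gamma$-fold enlargements have bounded overlap. Since $k\ge3$, the enlargements lie in $B_R$, and each of $\lambda$, $w$, $r$ varies by a bounded factor on each of them. By Step 1, Proposition \ref{p:resid} applies on each ball. Summing,
\begin{equation}\label{e:small}
\int_{B_{R_2}}\frac\lambda w|\Rc|^2\le C\int_{B_R}\frac\lambda w\big(|u|^2+\tau^{-4}r^{2\nu}|Du|^2\big)\le\frac C{(\log\tau)^2}\int_{B_R}\lambda w\Jc^2,
\end{equation}
where $\Jc$ is computed for $u$. These integrals are finite, because $u$ vanishes to infinite order.

\emph{Step 3: proof of \eqref{e:step}.} Let $\chi$ be a cutoff supported in $B_{R_2}$, equal to $1$ on $B_{R_3}$, with $|D\chi|\le C/(\eta R)$. Lemma \ref{l:carleman} applies to $\chi u$, since a further cutoff at the origin can be removed by the infinite order of vanishing. The residual of $\chi u$ is $\chi\Rc+O(|D\chi||u|)$.

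Use \eqref{e:small}, and absorb the part of its right side that lies in $B_{R_3}$. The function $\lambda w$ is decreasing. On $B_R\setminus B_{R_3}$, the quantities $w^{-1}$, $\theta/r$ and $|D\chi|$ are at most $\tau^C$, because $\tau\ge1/R$. We obtain
\[
\int_{B_{R_3}}\lambda w\,(|u|^2+|Du|^2)\le\tau^C(\lambda w)(R_3)\,R^N .
\]
Since $r\partial_r\log(\lambda w)\le-\tau$, it follows for $s\le R_4$ that
\[
\int_{B_s}(|u|^2+|Du|^2)\le\tau^CR^N(s/R_3)^\tau\le\tau^C(2s)^N(1-\eta)^{\tau-N}\le(s/\tau^2)^N .
\]
The last inequality holds because $\tau$ is large. This proves \eqref{e:step}.
\end{proof}

\section{Decay of the frequency and proof of Theorem \ref{t:flat}}

For $x\in A$, freeze the coefficients at $(p_x,P_x)$, and let $H(x,r)$, $D(x,r)$, $I(x,r)$ be the quantities of $u$ centered at $x$. Since $\Phi(p_x,P_x)=0$, the quadratic form \eqref{e:hess} is nonnegative.

\begin{lemma}\label{l:bounded}
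For each $x\in A$ there is $C_x$ such that, for all $r\le1/C_x$, we have $H(x,r)>0$ and
\begin{equation}\label{e:bounded}
I(x,r)\le C_x,\qquad H(x,2r)\le C_xH(x,r),\qquad r^{2-m}\int_{B_r(x)}|\Rc|^2\le C_xr^{2\nu}H(x,r).
\end{equation}
\end{lemma}

\begin{proof}
Omit $x$ and put $U=H+D$. The function $r^mU(r)$ is nondecreasing. By \eqref{e:nearA} and Proposition \ref{p:resid}, there is $\Gamma_1\ge2$ such that for small $r$
\begin{equation}\label{e:U}
r^{2-m}\int_{B_r}|\Rc|^2\le Cr^{2\nu}U(\Gamma_1r),\qquad\Err(r)\le Cr^\nu U(\Gamma_1r).
\end{equation}
By Proposition \ref{p:ucp}, there are $M$ and arbitrarily small radii $r_0$ with $0<U(\Gamma_1^2r_0)\le MU(r_0/2)$. For small such $r_0$, \eqref{e:cacc} at radius $r_0/2$ gives $U(\Gamma_1^2r_0)\le CMH(r_0)$. So on $[r_0,\Gamma_1r_0]$ we have $I\le I_0:=CM$ and $\Err\le CMr^\nu H$.

Suppose that $H>0$, $I\le I_0+1$ and $\Err\le H$ on $[r,\Gamma_1r_0]$. By \eqref{e:freq}, $U(\Gamma_1s)\le C(I_0)H(s)$ for $s\in[r,r_0]$. Then \eqref{e:U} gives $\Err(s)\le C(I_0)s^\nu H(s)$, and \eqref{e:freq} gives $I(s)\le I_0+C(I_0)r_0^\nu$. If $r_0$ is small, these bounds improve strictly on those we assumed. By continuity they hold for all $r\le r_0$, and \eqref{e:bounded} follows.
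\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flat}]
Splitting $A$ into countably many Borel sets, we may assume that $C_x$ is constant. From now on constants may depend on it. Note that $H(x,r)$ and $H(x',r)$ are comparable when $|x-x'|\le r$.

\emph{Step 1: power decay.} By \eqref{e:freq} and \eqref{e:bounded}, for large $C_0$ the function $\Nc(x,r)=I(x,r)+C_0r^\nu$ satisfies
\[
\dot\Nc\ge r^\nu+\frac2{r^mH}\int\psi|y\cdot Du-Iu|^2
\]
in normalized coordinates at $x$. Choose a radius in $[16r,32r]$ at which $\dot\Nc$ is at most its mean with respect to $dr/r$. If $0\le\alpha\le\Nc(x,0)$, the value of $I$ at that radius differs from $\alpha$ by at most $\Nc(x,32r)-\alpha+Cr^\nu$. Hence, in the original coordinates,
\begin{multline}\label{e:hom}
r^\nu+\frac1{r^mH(x,r)}\int_{B_{4r}(x)}|(y-x)\cdot Du-\alpha u|^2\\
\le C\Big[\Nc(x,32r)-\Nc(x,r)+(\Nc(x,32r)-\alpha)^2\Big].
\end{multline}

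Let $x_0,\dots,x_{m-2}\in A$ be $(\rho,r)$-independent with $\Nc(x_l,0)\ge\alpha$, and let $V$ be spanned by the vectors $x_l-x_0$. Subtracting the expressions $(y-x_l)\cdot Du-\alpha u$ from one another, we see that \eqref{e:hom} controls the first two terms on the right of Lemma \ref{l:cyl}, applied at the center $x_0$ and scale $r$. By \eqref{e:bounded}, the other two terms contribute at most $Cr^\nu H(x_0,r)$. This proves \eqref{e:crit} with $k=m-2$.

We apply Lemma \ref{l:decay}. After discarding a set of dimension at most $m-3$ and splitting $A$ again, we may assume that for some $\alpha$, some $\kappa\in(0,\nu/2]$ and some $r_0>0$,
\[
\Nc(x,0)=\alpha,\qquad\Nc(x,r)-\alpha\le r^{2\kappa}\qquad\text{for all }x\in A,\ r\le r_0 .
\]
Since $u$ is Lipschitz and vanishes at $x$, we have $H(x,r)\le Cr^2$. By \eqref{e:freq}, $\alpha\ge1$.

\emph{Step 2: convergence.} In normalized coordinates at $x$, put $u_r(y)=u(ry)/H(x,r)^{1/2}$ and $w_r=|u_r|^2$. By \eqref{e:hom} and \eqref{e:bounded}, $u_r$ is bounded in $W^{1,2}(B_1)$, and both $y\cdot Du_r-\alpha u_r$ and the residual of $u_r$ are $O(r^\kappa)$ in $L^2(B_1)$. Also $F/H=\alpha+O(r^\kappa)$. Hence
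\[
r\partial_rw_r=2\big\langle u_r,\ y\cdot Du_r-\tfrac FHu_r\big\rangle=O(r^\kappa)\qquad\text{in }L^1(B_1).
\]
So $w_r$ converges in $L^1(B_1)$ at the rate $r^\kappa$.

Define the bilinear form $L_{x,r}(v,v')=\int\phi\,\langle\partial_vu_r,\partial_{v'}u_r\rangle$. For a unit vector $v$, let $\zeta=\phi-\psi\,(v\cdot y)^2$. Use \eqref{e:inner} with $X=\phi\,(v\cdot y)v$, and then \eqref{e:outer} with $\zeta$. This gives
\begin{align*}
2L_{x,r}(v,v)&=\int2\psi\,(v\cdot y)\langle y\cdot Du_r,\partial_vu_r\rangle+\zeta|Du_r|^2+O(r^\kappa)\\
&=\int w_r\Big(\tfrac12\Delta\zeta-\alpha\,\partial_v\big(\psi\,(v\cdot y)\big)\Big)+O(r^\kappa).
\end{align*}
Therefore $L_{x,r}$ converges at the rate $r^\kappa$ to a nonnegative form $L_x$, whose trace is $\alpha>0$.

Since $\Lambda^{jk}=-\Lambda^{kj}$, the first order system expresses $\partial_vu_r$ through the derivatives in directions orthogonal to $v$, up to the residual. So $L_x(v,v)\le C(\tr L_x-L_x(v,v))$ for every unit vector $v$. It follows that $L_x$ has rank at least $2$.

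\emph{Step 3: conclusion.} Transport $L_{x,r}$ and $L_x$ to the original coordinates, and regard them as linear maps. Let $x,x'\in A$ with $|x-x'|\le r$. The weights and metrics that define $L_{x,r}$ and $L_{x',r}$ differ by $O(r^\mu+|x-x'|/r)$. By \eqref{e:bounded}, so do the maps themselves.

Subtracting $(y-x')\cdot Du-\alpha u$ from $(y-x)\cdot Du-\alpha u$ and using \eqref{e:hom}, we get $L_{x,r}(x'-x,x'-x)\le Cr^{2+2\kappa}$. By the Cauchy--Schwarz inequality, $|L_{x,r}(x'-x)|\le Cr^{1+\kappa}$.

So Lemma \ref{l:whitney} applies at every point of $A$, with $d=m$ and $k=m-2$. Countably many of the resulting submanifolds cover $A$. This proves Theorem \ref{t:flat}, and with it Theorem \ref{t:main}.
\end{proof}

\part{Failure for H\"older semicalibrations}\label{pt:ex}

\section{Proof of Theorem \ref{t:example}}

The example consists of two sheets that touch along $Z$. Large singular sets for almost minimizers were constructed in \cite{GS}, and the flexibility of rough semicalibrations is noted in the introduction of \cite{MPSS}.

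Let $B\subset\R^m$ be an open ball containing $Z$. Choose a smooth function $d:\R^m\to[0,1]$ with zero set $Z$. Let $g=e^{-1/d}$, extended by $0$ on $Z$. Then $g$ is smooth, and on $B$
\[
|Dg|\le Cg\log^2(1/g)\le C_\alpha g^\alpha\qquad\text{for every }\alpha<1 .
\]
Let $T$ be the sum of the graphs of $0$ and $g$ over $B$, in $\R^{m+1}\subset\R^{m+n}$. On the union of the graphs define $P(x,0)=0$ and $P(x,g(x))=Dg(x)$. These definitions agree over $Z$, where $Dg=0$.

The map $P$ is Lipschitz on each graph. For points on different graphs,
\[
|P(x,g(x))-P(x',0)|\le C_\alpha g(x)^\alpha\le C_\alpha|(x,g(x))-(x',0)|^\alpha .
\]
So, after increasing the constants $C_\alpha$, the map $P$ has the concave modulus of continuity $\inf_{\alpha<1}C_\alpha t^\alpha$. McShane's formula extends each component of $P$ to $\R^{m+n}$ with the same modulus.

Regard $P$ as an $n\times m$ matrix with one nonzero row, and let $\omega_p$ be the $m$-covector dual to $\xi(P(p))/|\xi(P(p))|$. This form has comass $1$, is of class $C^{0,\alpha}$ for every $\alpha<1$, and semicalibrates $T$.

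Outside $Z\times\{0\}$ the two graphs are disjoint, so $T$ is regular there with density $1$. Each point of $Z\times\{0\}$ has density $2$. Since $Z$ is nowhere dense, such a point is a limit of points of density $1$, and is therefore singular. \qed

\end{document}
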